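\documentclass{article}

\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corl}[theorem]{Corollary}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\epsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\TO}{\mathrm{TOP}/\mathrm{O}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{Factoring Quasiconformal Mappings in Dimensions Five and Higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A quasiconformal map of the plane is a composition of maps whose dilatation is as close to $1$ as we wish. The proof solves the Beltrami equation, which is overdetermined in space, and it is a long-standing conjecture that the conclusion nevertheless holds in $\R^n$. We prove this conjecture for every $n \ge 5$, with a number of factors depending only on the dimension and the two dilatations. The corresponding statement is known to fail for some closed manifolds of these dimensions. The factors are built in nested generations, and the main tool is a way of correcting a conformal structure on nested sets of small measure.
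\end{abstract}

\tableofcontents

\section{Introduction}

A homeomorphism $f$ of $\R^n$ is called $K$-quasiconformal when it belongs to $W^{1,n}_{\mathrm{loc}}$ and $|Df|^n \le K \det Df$ almost everywhere. The least such $K$ is its dilatation. Dilatations at worst multiply under composition, and our subject is the reverse process of breaking a map into nearly conformal pieces. In the plane, one can scale down the Beltrami coefficient and solve the resulting equation. This gives the following classical result; see \cite{Lehto}.

\begin{theorem}
Every $K$-quasiconformal map of $\R^2$ is a composition of $N$ maps that are $K^{1/N}$-quasiconformal, for any $N \ge 1$.
\end{theorem}

In space there is no comparable existence theory. That factorization into maps of small dilatation should still be possible is an old conjecture, recorded as the quasiconformal half of \cite[Conjecture 1.1]{FM}. Fletcher and Markovic \cite{FM} proved it for $C^1$ diffeomorphisms of the sphere, with no bound on the number of factors in terms of the dilatation. David, Romney and Schul \cite{DRS} factored bi-Lipschitz embeddings of a cube outside an exceptional set of small measure.

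There are negative results as well. He and Liu \cite{HL} showed that in space one cannot always have the dilatations of the factors multiply to that of the map. More recently, McMillan \cite{McM} found quasiconformal maps on closed manifolds of dimension at least five that have no factorization into maps of small dilatation. We show that in these same dimensions the conjecture itself is true. Our main theorem is

\begin{theorem}\label{thm:main}
Let $n \ge 5$, $K \ge 1$ and $\eps > 0$. There is an $N = N(n,K,\eps)$ such that every $K$-quasiconformal map of $\R^n$ is a composition of $N$ maps of $\R^n$ that are $(1+\eps)$-quasiconformal.
\end{theorem}

The statement for the sphere $S^n$ follows by a M\"obius normalization. The proof uses compactness and gives no explicit $N$. It also yields the following approximation result, which is due to Kiikka \cite{Kiikka} in dimensions two and three.

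\begin{corl}\label{corl:smooth}
For $n \ge 5$, every $K$-quasiconformal map of $\R^n$ is a locally uniform limit of $K_1$-quasiconformal diffeomorphisms, where $K_1 = K_1(n,K)$.
\end{corl}

Our starting point is the Cantor construction of Bongers \cite{Bongers}, which builds on that of Uriarte-Tuero \cite{UT}. There, infinitely many generations of radial stretches are composed, and the dilatation does not accumulate because each generation is conformal on the disks that carry all the later ones. If a map is built in this way, then all of its generations can be factored at the same time. We will cut an arbitrary quasiconformal map into generations carried by nested open sets of rapidly decreasing density. These sets need not be unions of disjoint balls, and a partly completed generation is far from conformal on them. The main point is that the conformal structure on such sets can be restored, up to a small error that does not accumulate either.

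Several other ideas are borrowed. The correction combines Iwaniec's discovery that the linear dilatation is not rank-one convex \cite{Iwaniec}, Kuiper's corrugations \cite{Kuiper}, and a weak-type argument of Allard \cite{Allard} and De Philippis and Rindler \cite{DR}. The generations come from a stopping time in the manner of David and Semmes \cite{DS}; such decompositions were applied to factorization in \cite{DRS}. Uniform smoothness comes from the method of finitely many local models of Carleson \cite{Carleson} and Tukia and V\"ais\"al\"a \cite{TV}.

Section 2 collects notation and quoted results. Section 3 corrects conformal structures, Section 4 constructs the generations, and Section 5 proves the main theorem.

\section{Prerequisites}

Constants $C, c$ and the relation $\approx$ depend only on $n$ and $K$ unless we say otherwise. A cube $Q$ has center $x_Q$ and side $\ell(Q)$, and $\lambda Q$ is its concentric dilate.

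We use the following standard facts \cite{Vaisala}. The $K$-quasiconformal maps of $\R^n$ and their inverses are uniformly quasisymmetric, and those fixing $0$ and $e_1$ form a compact family. A sense-preserving homeomorphism whose metric dilatation is bounded everywhere is quasiconformal, quantitatively. We also use Gehring's theorem \cite{Gehring} in this form: there is a $\beta = \beta(n,K) > 0$ such that for any measurable subset $E$ of a ball or cube $Q$,
\begin{equation}\label{eq:gehring}
c \left(\frac{|E|}{|Q|}\right)^{1/\beta} \le \frac{|f(E)|}{|f(Q)|} \le C \left(\frac{|E|}{|Q|}\right)^{\beta}.
\end{equation}

\textbf{Conformal structures.} Let $\cS$ be the space of positive definite matrices modulo positive scalars. If $\mu_i$ are the eigenvalues of $T^{-1}G$, put
$$d(G,T)^2 = \min_{c \in \R} \sum_i (\log \mu_i - c)^2.$$
This is a Riemannian symmetric space of nonpositive curvature. Its balls are convex, and the point $[G,T]_s$ at time $s \in [0,1]$ on the geodesic from $G$ to $T$ is smooth in all variables. An invertible matrix $P$ acts isometrically by $P^*G = P^{\top} G P$. For a field $G$ with values in $\cS$, we write $(h^*G)(x) = Dh(x)^* G(h(x))$. If $g$ and $h$ are quasiconformal, then
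\begin{equation}\label{eq:close}
d(g^*I, h^*I) \le \eps \text{ a.e.} \quad \Longrightarrow \quad g \circ h^{-1} \text{ is } e^{n\eps}\text{-quasiconformal}.
\end{equation}

\textbf{Scales.} A \emph{scale} is a $1$-Lipschitz function $\rho : \R^n \to [0,\infty)$. We write $\Omega = \{\rho > 0\}$, and likewise $\Omega'$ and $\Omega_k$ for scales $\rho'$ and $\rho_k$. A field is \emph{$A$-Lipschitz at scale $\rho$} if it is locally Lipschitz on $\Omega$ with gradient at most $A/\rho$.

Let $\cW(\rho)$ consist of the maximal dyadic cubes with $\ell(Q) \le a \inf_Q \rho$, where $a \le 1/(100n)$. They tile $\Omega$, and $a\rho/3 \le \ell(Q) \le a\rho$ on $Q$. They can be given $J = J(n)$ colors so that the cubes $7Q$ of any one color are disjoint. Since $J$ does not depend on $a$, we can fix $a = a(n)$ so small that $2J+2$ successive displacements, each inside some $7Q$, move any $x$ by at most $\rho(x)/20$. This remains true if some of the cubes belong to smaller scales.

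Let $\phi_Q$ be the usual smooth partition of unity subordinate to the cubes $2Q$. To \emph{smooth $v$ at scale $\rho$} with a small parameter $\theta$ is to replace it on $\Omega$ by $\sum_Q \phi_Q v_Q$, where $v_Q$ is the mollification of $v$ with radius $\theta \ell(Q)$. Where $v$ has local Lipschitz constant $L$, this changes $v$ by $O(\theta L \rho)$. The new derivative is $\sum_Q \phi_Q Dv_Q + O(\theta L)$, and the second derivative is $O(L/\theta\rho)$.

\begin{defn}
A scale $\rho' \le \rho$ is \textbf{$\delta$-thin} in $\rho$ if $|\Omega' \cap B(x,\rho(x)/2)| \le \delta \rho(x)^n$ for all $x$. A decreasing sequence of scales is \textbf{thin}, with modulus $\delta(M) \to 0$, if $\rho_{k+M}$ is $\delta(M)$-thin in $\rho_k$ for all $k$ and $M$.
\end{defn}

As $\Omega'$ contains $B(x,\rho'(x)/2)$, thinness implies that
\begin{equation}\label{eq:drop}
\rho' \le C \delta^{1/n} \rho.
\end{equation}

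\begin{lemma}\label{lemma:push}
Let $(\rho_k)$ be thin and let $h$ be $K$-quasiconformal. There is a thin sequence $(r_k)$ with $r_k(h(x)) \approx \diam h(B(x,\rho_k(x)))$. Its modulus depends only on $n$, $K$ and the modulus of $(\rho_k)$.
\end{lemma}

\begin{proof}
Let $\lambda_k(x)$ be the minimum of $|h(z) - h(x)|$ over $|z - x| = \rho_k(x)/2$, and put $r_k(y) = \inf_z (\lambda_k(z) + |y - h(z)|)$. These are decreasing scales. If $|z - x| \ge \rho_k(x)/2$ then $|h(z) - h(x)| \ge \lambda_k(x)$, and otherwise $\lambda_k(z) \approx \lambda_k(x)$ by quasisymmetry. Hence $c\lambda_k \le r_k \circ h \le \lambda_k$. Thinness follows by applying (\ref{eq:gehring}) on $B(x,\rho_k(x)/2)$.
\end{proof}

\textbf{Topology.} Let $Q$ be the unit cube, $A$ a finite union of closed cubes, and $A'$ an open neighborhood of $A$; these may be empty. An embedding $e : \operatorname{int} 4Q \to \R^n$ is \emph{$\delta$-admissible} if $|e - \id| \le \delta$ and $e = \id$ on $A' \cap \operatorname{int} 4Q$. We quote three results.

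\begin{itemize}
\item[(T1)] (Edwards and Kirby \cite[Theorem 5.1]{EK}.) Given $\eps > 0$, there are a $\delta > 0$ and a continuous assignment $e \mapsto \chi_e$ from $\delta$-admissible embeddings to homeomorphisms of $\R^n$ supported in $3Q$, such that $|\chi_e - \id| < \eps$, $\chi_e = e$ near $2Q$, and $\chi_e = \id$ near $A$.

\item[(T2)] (Kirby and Siebenmann \cite[Essay I, 4.1; Essay IV, 10.1; Essay V, \S 5]{KS}.) Let $n \ge 5$, let $Z \subset \R^n$ be a closed subpolyhedron, and let $\chi$ be a homeomorphism of $\R^n$ that is a local diffeomorphism near $Z$. The concordance class relative to $Z$ of the smooth structure pulled back by $\chi$ is a homotopy class $o(\chi)$ of maps $(\R^n, Z) \to (\TO, *)$. It is compatible with shrinking $Z$, and is unchanged by isotopies of $\chi$ that are stationary near $Z$. If $o(\chi) = o(\chi')$, then $\chi' \omega \chi^{-1}$ is a diffeomorphism for some homeomorphism $\omega$ that is the identity near $Z$ and is uniformly as close to the identity as we wish. The space $\TO$ is simply connected and its homotopy groups are finite.

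\item[(T3)] (Cerf \cite{Cerf}; Kervaire and Milnor \cite{KM}.) For $n \ge 5$, the compactly supported diffeomorphisms of an open $n$-cube form finitely many classes under compactly supported smooth isotopy. By rescaling, each class has a member supported in any given ball of the cube.
\end{itemize}

\section{Corrections on Thin Sets}

In this section $n \ge 3$. We wish to move a conformal structure $G$ towards a target $T$ at every point of a thin set. Progress will be measured by
$$V(G,T) = \min_{c \in \R} \sum_i (\log \mu_i - c)^6,$$
where $\mu_i$ are again the eigenvalues of $T^{-1}G$. We have $V^{1/6} \le d \le n V^{1/6}$, and $V$ is smooth where $G \ne T$ by the implicit function theorem. There will be two ways of lowering $V$. The first uses thinness, through the following lemma. Statements of this kind in the plane go back to \cite{ACP}.

\begin{lemma}\label{lemma:div}
There is a constant $C_n$ with the following property. For each $\theta > 0$ there is a $\delta > 0$ such that, if $\rho'$ is $\delta$-thin in $\rho$, then some $C_n$-Lipschitz vector field $v$ on $\R^n$ with $|v| \le \theta \rho$ is smooth on $\Omega'$ and satisfies
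$$\dv v \ge \tfrac12 \quad \text{and} \quad \rho' |D^2 v| \le C_n \qquad \text{on } \Omega'.$$
\end{lemma}

\begin{proof}
First let $U$ be a subset of the unit torus with $|U| \le 1/2$. We claim that some periodic field has $\dv v \ge 1$ a.e.\ on $U$ and $\|Dv\|_\infty \le L$, where $L$ depends only on $n$.

If not, we can strictly separate the weakly compact convex set $\{\dv v : \|Dv\|_\infty \le L\}$ from the closed convex set $\{g : g \ge 1 \text{ on } U\}$ in $L^2$. The separating function $\lambda$ must be nonnegative and vanish off $U$. Normalizing it by $\int \lambda = 1$, we get $|\int \lambda \dv v| \le L^{-1} \|Dv\|_\infty$. By the Hahn--Banach theorem there is a matrix measure $\tau$ of mass at most $C/L$ with $\int \lambda \dv v = \int Dv : d\tau$ for smooth $v$. Testing with gradients shows that
$$\lambda - 1 = \sum_{i,j} \partial_i \partial_j \Delta^{-1} \tau_{ij}.$$
Mollify, apply the weak $(1,1)$ inequality for second order Riesz transforms, and pass to the limit. This gives $|\{|\lambda - 1| > 1/2\}| \le C/L$. But this set contains the complement of $U$, which is a contradiction for large $L$.

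Now take $Q \in \cW(\rho)$ and project $\Omega' \cap 2Q$ to the torus of side $\theta' \ell(Q)$. If $\delta$ is small in terms of $\theta'$, the image fills at most half of the torus. The claim gives an $L$-Lipschitz field $w_Q$ with $|w_Q| \le C\theta' \ell(Q)$ and $\dv w_Q \ge 1$ a.e.\ on $\Omega' \cap 2Q$. The sum $\sum_Q \phi_Q w_Q$, extended by zero, is $C$-Lipschitz, is at most $C\theta'\rho$, and has divergence at least $1 - C\theta'$ on $\Omega'$. Smooth it at scale $\rho'$ with a small parameter depending only on $n$. By (\ref{eq:drop}), the result is as required when $\theta'$ and $\delta$ are small.
\end{proof}

This will lower $V$ whenever its gradient is an invertible matrix. The exponent $6$ was chosen so that, in the remaining case, $V$ fails to be rank-one convex in the way that Iwaniec found for the linear dilatation.

\begin{lemma}\label{lemma:algebra}
Let $G \ne T$, put $\Phi(Y) = V((I+Y)^*G, T)$, and write $D\Phi(0)Y = \tr(\nu Y)$. If $\nu$ is singular, then there are vectors $\xi, b, b'$ such that
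$$\tr(\nu b \xi^{\top}) = 0, \qquad \tr(\nu b' \xi^{\top}) = 1, \qquad q := -\frac12 \frac{d^2}{ds^2}\Big|_{s=0} \Phi(s b\xi^{\top}) > 0.$$
\end{lemma}

\begin{proof}
The statement is invariant under linear changes of coordinates. So we take $T = I$ and $G = \operatorname{diag}(\mu_i)$, scaled so that the minimizing $c$ is zero. This means that $\sum (\log \mu_i)^5 = 0$. Put $\chi(\mu) = (\log \mu)^6$. The sum of $\chi$ over the eigenvalues of $(I+Y)^{\top} G (I+Y)$ is a smooth majorant of $\Phi$ that agrees with it at $0$. Thus $\nu = \operatorname{diag}(2\mu_i \chi'(\mu_i))$, and it is enough to prove the second derivative inequality for this majorant.

Since $\nu$ is singular and $G \ne I$, we may assume that $\mu_1 > 1 > \mu_2$ and $\mu_3 = 1$. As $\chi'(\mu_1) > 0 > \chi'(\mu_2)$, we can pick nonzero $\xi_1, \xi_2$ with
\begin{equation}\label{eq:balance}
\sum_{k=1}^2 \chi'(\mu_k)(\mu_k + 1)\xi_k^2 = 0.
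\end{equation}
Let $w_k = -(\mu_k+1)\xi_k/2$, and for small $\theta > 0$ put
$$\xi = (\theta\xi_1, \theta\xi_2, 1, 0, \dots, 0), \qquad w = (\theta w_1, \theta w_2, 1, 0, \dots, 0), \qquad b = G^{-1}w.$$
Then
$$(I + sb\xi^{\top})^{\top} G (I + sb\xi^{\top}) = G + s(w\xi^{\top} + \xi w^{\top}) + s^2 (1 + O(\theta^2))\, \xi\xi^{\top}.$$
Only the leading $3 \times 3$ block changes, and its eigenvalues are simple. The third of them contributes $O(s^6)$ to the majorant. The coefficient of $s$ in the majorant is $2\theta^2 \sum_{k \le 2} \chi'(\mu_k) w_k \xi_k$, which vanishes by (\ref{eq:balance}). By second order perturbation theory, the coefficient of $s^2$ is, up to $O(\theta^4)$,
\begin{align*}
\theta^2 \sum_{k=1}^2 \chi'(\mu_k) \left(\xi_k^2 + \frac{(w_k + \xi_k)^2}{\mu_k - 1}\right)
&= \frac{\theta^2}{4} \sum_{k=1}^2 \chi'(\mu_k)(\mu_k + 3)\xi_k^2 \\
&= -\frac{\theta^2}{4} \sum_{k=1}^2 \chi'(\mu_k)(\mu_k - 1)\xi_k^2,
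\end{align*}
where (\ref{eq:balance}) was used again. This is negative, so $q > 0$ for small $\theta$. Finally, a multiple of $e_1$ serves as $b'$.
\end{proof}

We can now prove our substitute for conformality on the disks of a Cantor construction.

\begin{theorem}\label{thm:correct}
Given a compact set $\cK \subset \cS$, numbers $\eps, A > 0$ and a modulus of thinness, there is an integer $M$ with the following property. Let $(\rho_k)$ be thin with this modulus. Let $G$ and $T$ be $A$-Lipschitz at scale $\rho_0$, with $T \in \cK$ and $d(G,T) \le 2\eps$ on $\Omega_0$. Then there is a sense-preserving bi-Lipschitz homeomorphism $\psi$ of $\R^n$, equal to the identity off $\Omega_0$, such that
\begin{itemize}
\item[(i)] $d(\psi^*G, T) \le 3n\eps$ almost everywhere on $\Omega_0$;
\item[(ii)] $\psi^*G$ is $1$-Lipschitz at scale $\rho_M$, and $d(\psi^*G, T) \le \eps$ on $\Omega_M$.
\end{itemize}
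\end{theorem}

\begin{proof}
Let $X$ be the compact set of pairs $(G,T)$ with $T \in \cK$ and $(\eps/2n)^6 \le V \le (3\eps)^6$. By Lemma \ref{lemma:algebra}, each pair in $X$ has a neighborhood of one of two kinds.
\begin{itemize}
\item On a neighborhood of the first kind, there is a fixed invertible matrix $\nu_0$ such that $\tr(\nu \nu_0^{-1} Y) \ge 1/4$ whenever $|Y| \le C_n$ and $\tr Y \ge 1/2$.
\item On one of the second kind, the conclusion of Lemma \ref{lemma:algebra} holds with a fixed $\xi$ and smooth $b, b', q$. To arrange this at nearby pairs, rescale $b'$ and add a multiple of it to $b$.
\end{itemize}
Choose finitely many smooth functions $\alpha_i$ with values in $[0,1]$, each compactly supported in such a neighborhood, and an $r > 0$, so that on the $r$-ball about any point of $X$ some $\alpha_i$ is identically $1$.

The map $\psi$ will be a composition of finitely many \emph{moves} $\id + u$, each of which replaces $G$ by $(\id + u)^*G$ and leaves $T$ alone. Before each move we have a current scale $\rho$ from the sequence, and a known Lipschitz bound for $G$ at that scale. All moves use the same small amplitude $s$. We write $\alpha(x) = \alpha_i(G(x),T(x))$, and $o(1)$ denotes an error that can be made uniformly as small as we wish after $s$ is fixed.

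\textbf{Moves of the first kind.} Let $\tilde\alpha$ be a fine smoothing of $\alpha$ at scale $\rho$. Take $v$ from Lemma \ref{lemma:div} with $\theta$ very small, where $\rho'$ is a member of the sequence sufficiently far beyond $\rho$. Put $u = -s\tilde\alpha\, \nu_0^{-1} v$. Then $|u| = o(1)\rho$ and $Du = Y + o(1)$, where $Y = -s\alpha\, \nu_0^{-1} Dv$. On $\Omega'$ we have, for small $s$,
$$\Phi(Y) - \Phi(0) \le -s\alpha/4 + O(s^2\alpha^2) \le -s\alpha/8.$$
After this move, $\rho'$ becomes the current scale.

\textbf{Moves of the second kind.} Here we make two moves, indexed by $p = 0, 1$, and keep the scale. Let $\zeta_0, \zeta_1$ be Lipschitz functions of $\log_2 \rho$ with values in $[0,1]$ and $\max(\zeta_0,\zeta_1) = 1$, where $\zeta_p$ is supported in the bands $|\log_2 \rho - k| \le 2/3$ with $k \equiv p \pmod 2$. Put $\sigma = s\alpha\zeta_p$, and let $c_1$ and $c_2$ be fine smoothings at scale $\rho$ of $\sigma b$ and $\frac12 q\sigma^2 b'$. They are supported in slightly larger bands, which are still separated. On the $k$th band put
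$$u(x) = \lambda c_1(x) \sin\vartheta + \tfrac12 \lambda c_2(x) \sin 2\vartheta, \qquad \vartheta = \frac{x \cdot \xi}{\lambda}, \quad \lambda = \theta 2^k,$$
with $\theta$ very small, and put $u = 0$ elsewhere. Again $|u| = o(1)\rho$ and $Du = Y + o(1)$, now with $Y = (\sigma b \cos\vartheta + \frac12 q\sigma^2 b' \cos 2\vartheta)\xi^{\top}$. At every point of $\Omega$,
$$\Phi(Y) - \Phi(0) = \tfrac12 q\sigma^2 \cos 2\vartheta - q\sigma^2\cos^2\vartheta + O(\sigma^3) \le -q\sigma^2/4.$$

\textbf{Iteration.} In both cases $u$ is $O(s)$-Lipschitz and vanishes off $\Omega$, so the move is a bi-Lipschitz homeomorphism preserving $\Omega$. The new structure at $x$ is within $o(1)$ of $(I+Y)^*G(x)$, and so within $O(s)$ of the old one. The constants in $O(s)$ depend only on the cover of $X$. The bounds on $D^2u$ show that the new structure is Lipschitz at the new current scale, with a known constant.

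A \emph{round} consists of the moves for all the $\alpha_i$ in turn. Fix $s$ so small that a round changes the structure at a point by less than $r$, and changes $V$ by less than $\eps^6$. Consider a point that stays in the current open set throughout a round. No move raises $V$ there by more than $o(1)$. If its initial pair lies in $X$, then some move has $\alpha = 1$ there, and also $\zeta_p = 1$ if it is of the second kind. That move lowers $V$ by a fixed multiple of $s^2$, at least. Thus, with the errors small enough, there is a fixed $\gamma > 0$ such that after the round
$$V_{\mathrm{new}} \le \max\{V_{\mathrm{old}} - \gamma,\ (\eps/n)^6\}$$
at all such points. Initially $V \le (2\eps)^6$, so a bounded number of rounds gives $d \le \eps$ on the current open set.

At almost every point that leaves the current open set, we have $V \le (2\eps)^6 + \eps^6$ at that time, and later moves do not change the structure there. This proves (i). Finally, by (\ref{eq:drop}), passing to a later scale reduces the Lipschitz constant to $1$. The number of indices used at each stage depends only on the given data, which proves (ii).
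\end{proof}

\section{Smooth Generations}

From now on $n \ge 5$ and $f$ is a $K$-quasiconformal map of $\R^n$. We will approximate $f$ on a thin sequence of scales by smooth maps, with bounds that do not deteriorate along the sequence.

Put $m_Q = \diam f(Q)/\ell(Q)$. The \emph{normalization} of a map $F$ on $Q$ is
$$x \mapsto \frac{F(x_Q + \ell(Q)x) - f(x_Q)}{\ell(Q) m_Q}.$$
The normalizations of $f$ itself lie in a compact family of homeomorphisms. A family of smooth embeddings or isotopies is \emph{bounded} if the derivatives of each order, and the inverses of the spatial differentials, are uniformly bounded.

A homeomorphism $F$ of $\R^n$ is \emph{$\kappa$-close} at scale $\rho$ if $|f^{-1}F(x) - x| \le \kappa\rho(x)$ for all $x$. It is \emph{regular} at scale $\rho$ if it is a diffeomorphism on $\Omega$ and its normalized restrictions to the cubes of $\cW(\rho)$ form a bounded family. A regular $\frac1{10}$-close map is quasiconformal, quantitatively. Indeed, the metric dilatation of $f^{-1}F$ is bounded on $\Omega$, and it is at most $11/9$ off $\Omega$.

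A \emph{step} at scale $\rho$ consists of precomposing with smooth isotopies that start at the identity and are supported in disjoint cubes, each contained in some $7Q$ with $Q \in \cW(\rho)$. The step is \emph{bounded} if the rescaled isotopies form a bounded family. Bounded steps are uniformly bi-Lipschitz and preserve regularity, though they worsen the bounds.

We will use one elementary device repeatedly. If $e$ and $e_1$ belong to a bounded family and are sufficiently $C^1$-close near the support of a fixed cutoff function $\zeta$, then
\begin{equation}\label{eq:cutoff}
\psi_t = \id + t\zeta \cdot (e^{-1}e_1 - \id)
\end{equation}
is a bounded isotopy. It satisfies $e\psi_1 = e_1$ where $\zeta = 1$, and it fixes the points where $e = e_1$.

\begin{lemma}\label{lemma:local}
Let $Q, A, A'$ be as in (T1), and let $\cD$ be the group of diffeomorphisms that are smoothly isotopic to the identity with compact support in $\operatorname{int} 4Q$.
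\begin{itemize}
\item[(a)] Every homeomorphism supported in $3Q$ is a uniform limit of members of $\cD$.
\item[(b)] Given $\eps > 0$, there is a $\delta > 0$ such that the smooth $\delta$-admissible embeddings fall into finitely many classes, only one if $A' = \emptyset$, with the following property. For $e, e'$ in the same class, some $\psi \in \cD$ satisfies $|\psi - \id| < \eps$, $\psi = \id$ on $A$, and $e\psi = e'$ on $2Q$. If $e'$ is fixed and $e$ ranges over a bounded family, the isotopies can be taken from a bounded family.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Z_0$ be the complement of $\operatorname{int} \frac72 Q$, and let $W = \operatorname{int} \frac{15}4 Q$. If $\chi$ is supported in $3Q$, the Alexander trick shows that $o(\chi) = o(\id)$ relative to $Z_0$. By (T2), $\chi$ is approximated by diffeomorphisms supported in $\frac72 Q$. Their isotopy classes can be cancelled inside a tiny ball by (T3). This proves (a).

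For (b), take $Z = Z_0 \cup 2Q \cup A$. The quotient $\R^n/Z$ is a finite complex, so $o(\chi_e)$ has finitely many possible values. If $o(\chi_e) = o(\chi_{e'})$, then (T2) gives a diffeomorphism $\Psi = \chi_{e'}\omega\chi_e^{-1}$ with small displacement and compact support in $W$, such that $\Psi = \id$ on $A$ and $\Psi e = e'$ on $2Q$. For each value fix one $e'$, choose such a $\Psi_e$ for every $e$, and subdivide according to the isotopy class of $\Psi_e$ in $W$. By (T3) there are still finitely many classes. Two members $e, e''$ of one class are related by $\Psi = \Psi_{e''}^{-1}\Psi_e$, which is isotopic to the identity in $W$. For small $\delta$ the image of $e$ contains $\overline W$, and we take $\psi = e^{-1}\Psi e$, extended by the identity.

If $A' = \emptyset$, then $\R^n/Z \simeq S^n \vee S^1$. Since $\TO$ is simply connected, $o(\chi_e)$ is determined by its value relative to $Z_0$, which is trivial. The isotopy class of $\Psi$ can now be cancelled in a tiny ball in $W \setminus 3Q$, so one class suffices.

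For the last claim, use the Arzel\`a--Ascoli theorem to divide the bounded family into finitely many groups of small $C^1$ diameter on $W$. Use (\ref{eq:cutoff}) to make $e$ agree on $3Q$ with a fixed member of its group, and then use the isotopy belonging to that member.
\end{proof}

The next two lemmas treat the colors one at a time. For $0 \le j \le J$, let $A_j$ be the union of the cubes $(2 - j/J)Q$, over $Q \in \cW(\rho)$ of color at most $j$. Thus $A_0 = \emptyset$ and $A_J = \Omega$. When we work in a cube $Q$ of color $j$, the set $A$ is the union of those cubes $(2 - j/J)Q'$ of earlier colors that meet $7Q$. By enlarging them we choose open sets $A \subset A' \Subset A'' \Subset \operatorname{int} A_{j-1}$. After rescaling, only finitely many configurations occur.

The first lemma improves closeness at the cost of the bounds.

\begin{lemma}\label{lemma:closer}
There is a $\kappa = \kappa(n) \le 1/20$ with the following property. For every $\kappa' > 0$, a regular $\kappa$-close map $F$ can be made $\kappa'$-close by $J$ bounded steps. Their bounds depend only on $n$, $K$, $\kappa'$ and the bounds for $F$.
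\end{lemma}

\begin{proof}
The map $\varphi_0 = F^{-1}f$ has displacement at most $2\kappa\rho$. Its rescalings to the cubes, and those of its inverse, are equicontinuous. Suppose that $\varphi_{j-1}$ is the identity on $A_{j-1}$. Apply (T1) to its restriction to $4Q$, for each $Q$ of color $j$, and let $\chi_j$ be the product of the resulting homeomorphisms. Then $\varphi_j = \chi_j^{-1}\varphi_{j-1}$ is the identity on $A_j$. All $J$ applications of (T1) are allowed if $\kappa$ is small in terms of $n$, and we get $\varphi_0 = \chi_1 \cdots \chi_J$.

By the continuity in (T1) and induction on $j$, the rescaled pieces of the $\chi_j$ lie in a compact family of homeomorphisms. By Lemma \ref{lemma:local}(a), they can be approximated to any given accuracy from a finite subset of $\cD$. This gives maps $\psi_j$, and equicontinuity shows that $F\psi_1 \cdots \psi_J$ is $\kappa'$-close once the accuracy is high enough.
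\end{proof}

The second lemma restores the bounds at the cost of closeness. We keep the number $\kappa$ just obtained.

\begin{lemma}\label{lemma:standard}
There is a $\kappa_0 = \kappa_0(n) > 0$ with the following property. If $F'$ is $\kappa_0$-close and is a diffeomorphism on $\Omega$, then $J$ steps turn it into a $\kappa$-close map that is regular with bounds depending only on $n$ and $K$. If $F'$ is regular, then the steps are bounded in terms of $n$, $K$ and the bounds for $F'$.
\end{lemma}

We call a $\kappa$-close map with these bounds \emph{standard} at scale $\rho$.

\begin{proof}
We construct maps $F^0 = F', F^1, \dots, F^J$ such that $F^j$ is $\kappa_j$-close and has bounds on $A_j$ depending only on $n$ and $K$. Here $\kappa_J = \kappa$, and $\kappa_{j-1}$ is small in terms of $\kappa_j$ and $n$.

Fix a configuration. Consider all the normalizations $g$ of $F^{j-1}$ on cubes of color $j$ that can occur with this configuration, as $f$, $\rho$ and $F'$ vary. Each $g$ is a member of a compact family of homeomorphisms, precomposed with a map of displacement $O(\kappa_{j-1})$ on $7Q$. Moreover, these $g$ form a bounded family on $A_{j-1} \cap 7Q$. We can therefore divide them into finitely many groups, each with a fixed member $g_0$, such that $g^{-1}g_0$ is within $O(\kappa_{j-1})$ of the identity on $6Q$ and is as $C^1$-close to it as we wish on $A'' \cap 6Q$. The implied constant depends only on $n$.

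By (\ref{eq:cutoff}), there is a $\psi'$ supported in $A'' \cap 5Q$, with bounds depending only on $n$ and $K$, such that $g\psi' = g_0$ on $A' \cap 4Q$. Then $e = g_0^{-1} g\psi'$ is $O(\kappa_{j-1})$-admissible. Fix one representative of each class in Lemma \ref{lemma:local}(b). That lemma gives a $\psi''$ of small displacement, fixing $A$, such that $g\psi'\psi'' = g_0 e'$ on $2Q$ for one of the representatives $e'$.

Define $F^j$ by this modification in each cube of color $j$. On $2Q$ its normalization belongs to a finite list, and on $A$ it equals $g\psi'$. This gives the bounds on $A_j$. If $F'$ is regular, then by induction $e$ ranges over a bounded family, and the last claim of Lemma \ref{lemma:local} shows that the step is bounded.
\end{proof}

Apply (T2) with $Z = \emptyset$. Since $\R^n$ is contractible, $f\omega$ is a diffeomorphism for some $\omega$ of arbitrarily small displacement. Lemma \ref{lemma:standard} therefore gives a standard map at every constant scale $\rho \equiv R$. Letting $R \to 0$ proves Corollary \ref{corl:smooth}. We now come to the generations.

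\begin{theorem}\label{thm:generations}
For every $R > 0$ there are a thin sequence of scales with $\rho_0 \equiv R$ and $\rho_{k+1} \le \rho_k/2$, and $K_1$-quasiconformal maps $F_\tau$ for $\tau \ge 0$, with the following properties. If $k, l$ are integers and $\t, \tau' \in [k,l]$, then
\begin{itemize}
\item[(a)] $F_\tau$ is $\frac1{10}$-close at scale $\rho_k$;
\item[(b)] $F_\tau$ is a diffeomorphism on $\Omega_l$, and $\rho_l |D^2F_\tau| \le C|DF_\tau|$ there;
\item[(c)] if $|\tau - \tau'| \le 1$, then $|DF_\tau - DF_{\tau'}| \le C|\tau - \tau'|\,|DF_\tau|$ almost everywhere, and
$$|F_\tau(x) - F_{\tau'}(x)| \le C|\tau - \tau'| \diam f(B(x,\rho_k(x))).$$
\end{itemize}
The constants $K_1, C$ and the modulus of thinness depend only on $n$ and $K$.
\end{theorem}

\begin{proof}
Let $F_0$ be standard at scale $\rho_0$. Suppose that $F_k$ is standard at scale $\rho = \rho_k$. We construct $\rho' = \rho_{k+1}$ and a path to a map $F_{k+1}$ that is standard at scale $\rho'$. A small $\eta$ and then a large $\Lambda$ will be chosen in terms of $n$ and $K$.

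\textbf{Step 1: the next scale.} For $Q \in \cW(\rho)$, let $L_Q$ be the mean of $Df$ on $Q$, so that $|L_Q| \le Cm_Q$. The \emph{stopping cubes} of $Q$ are the maximal dyadic $S \subset Q$ on which the mean of $Df$ differs from $L_Q$ by more than $m_Q/\Lambda$. Call $Q$ \emph{good} if all of them have $\ell(S) \le \Lambda^{-2}\ell(Q)$. For good $Q$, put $P = \frac18 Q$ and
$$\sigma_Q(x) = \sup_S \big(\Lambda \ell(S) - \dist(x,S)\big)_+ \le \ell(Q)/\Lambda,$$
where an empty supremum is zero. Define the scale
$$\rho'(x) = \min\Big\{ \rho(x)/2,\ \inf_{Q \text{ good}} \max\big(\sigma_Q(x), \dist(x,P)\big) \Big\}.$$
Outside $\frac32 P$ we have $\dist(x,P) \ge c_n\rho(x)$. Hence $\rho' \ge c_n\rho$ outside all the cubes $\frac32 P$. For large $\Lambda$ and good $Q$, we also have $\rho' \ge \sigma_Q$ on $Q$, with equality on $P$.

We claim that for good $Q$ the matrix $L_Q$ is invertible, with $|L_Q^{-1}| \le C/m_Q$. Furthermore, let $\mathcal A(x) = f(x_Q) + L_Q(x - x_Q)$ and $u = \mathcal A^{-1}f - \id$. We claim that
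\begin{equation}\label{eq:affine}
|u(x) - u(y)| \le \eta \max\big(|x-y|, \sigma_Q(x)\big) \qquad \text{for } x, y \in \tfrac34 Q.
\end{equation}
To see this, take $x \in \frac34 Q$ and $r > 0$ with $\sigma_Q(x) \le r \le \ell(Q)/10$. A dyadic cube that meets $B = B(x,r)$ and has side in $(2r/\Lambda, 4r/\Lambda]$ cannot lie in a stopping cube, since that would force $\sigma_Q(x) > r$. So the means of $Df$ on all these cubes are within $m_Q/\Lambda$ of $L_Q$. It follows that
\begin{equation}\label{eq:weak}
\sup_{y \in B} |f(y) - f(x) - L_Q(y-x)| = o(1)\, m_Q r \qquad \text{as } \Lambda \to \infty,
\end{equation}
uniformly. Indeed, take a sequence of counterexamples, rescaled so that $x = f(x) = 0$ and $r = m_Q = 1$. If $\diam f(B)$ stays bounded, a subsequence converges uniformly, with weakly convergent derivatives. The condition on the means identifies the limiting derivative as $\lim L_Q$, which is a contradiction. If $\diam f(B) \to \infty$, the same argument applied to $f/\diam f(B)$ gives a quasiconformal limit with zero derivative on $B$, which is impossible.

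Chaining (\ref{eq:weak}) with $r = \ell(Q)/10$ shows that $|f - \mathcal A| = o(1)m_Q\ell(Q)$ on $\frac34 Q$. Quasisymmetry now bounds $L_Q^{-1}$, and (\ref{eq:affine}) follows for large $\Lambda$.

\textbf{Step 2: the path.} Use Lemma \ref{lemma:closer} to deform $F_k$ to a $\kappa'$-close map $F'$. If $\kappa'$ and $\eta$ are small, then $\mathcal A^{-1}F'$ is near the identity on $4P$ for each good $Q$. These maps form a bounded family after rescaling. Apply Lemma \ref{lemma:local}(b) on $P$, with $A' = \emptyset$ and $e' = \id$. In one bounded step, it makes our map equal to $\mathcal A$ on each $2P$. We take the parameters so small that the result is $c_n\kappa_0$-close at scale $\rho$.

Next, on $2P$ define $\tilde u = \sum_{S \in \cW(\rho')} u(x_S)\phi_S$ in $\Omega'$, and $\tilde u = u$ elsewhere. By (\ref{eq:affine}) and $\rho' \ge \sigma_Q$,
$$|\tilde u - u| \le C\eta\rho', \qquad |D^j \tilde u| \le C_j \eta (\rho')^{1-j} \text{ on } \Omega' \quad (j \ge 1).$$
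If $\rho'(z) = 0$, then also $|\tilde u(x) - u(z)| \le C\eta|x - z|$. Hence $\tilde u$ is $C\eta$-Lipschitz on $2P$. Let $\zeta$ be a smooth cutoff supported in $\operatorname{int} 2P$ and equal to $1$ on $\frac32 P$. Since $|\tilde u| \le C\eta\ell(Q)$, the product $\zeta\tilde u$ is also $C\eta$-Lipschitz. We continue the path on each $2P$ by
\begin{equation}\label{eq:linear}
\mathcal A \circ (\id + t\zeta\tilde u), \qquad 0 \le t \le 1,
\end{equation}
and call its endpoint $F''$.

By (\ref{eq:affine}) and quasisymmetry, $\diam f(B(x,\rho'(x))) \approx m_Q\rho'(x)$ on $2P$. Also $|F'' - f| \le C\eta m_Q\rho'$ there. For small $\eta$, quasisymmetry gives $|f^{-1}F'' - \id| \le \kappa_0\rho'$ on $2P$. Outside these cubes the same holds because $\rho' \ge c_n\rho$. Thus $F''$ is $\kappa_0$-close at scale $\rho'$, and the estimates above show that it is regular at that scale. Lemma \ref{lemma:standard} takes it, in $J$ bounded steps at scale $\rho'$, to a standard map $F_{k+1}$.

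Parametrize this path by $[k,k+1]$. It consists of $2J+1$ bounded steps and the segment (\ref{eq:linear}). Since $F_k$ was standard, none of the bounds depends on $k$. Each $F_\tau$ is $F_k$ precomposed with a uniformly bi-Lipschitz map, so it is $K_1$-quasiconformal. Properties (b) and (c) hold for (\ref{eq:linear}) by inspection, and for a bounded step applied to a regular map by the chain rule. Property (a) follows from our choice of $a$, once $\kappa$ is taken to be at most $1/40$.

\textbf{Step 3: thinness.} Let $E_k$ be the operator that averages over each cube of $\cW(\rho_k)$ and is the identity off $\Omega_k$. These are conditional expectations for increasing $\sigma$-algebras. We claim that there is a $k_0 = k_0(n,K)$ such that each $Q \in \cW(\rho_k)$ satisfies
\begin{equation}\label{eq:dichotomy}
|Q \setminus \Omega_{k+1}| \ge c|Q| \qquad \text{or} \qquad \int_Q |E_{k+k_0}Df - E_kDf|^2 \ge c\, m_Q^2 |Q|.
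\end{equation}
Call a stopping cube $S$ \emph{visible} if $\rho_{k+1} \le C_1\ell(S)$ on $S$, where $C_1 = 4\Lambda^2/a$. As the scales at least halve, a visible cube is measurable for $E_{k+k_0}$ when $k_0$ is large. By Jensen's inequality it contributes at least $\Lambda^{-2}m_Q^2|S|$ to the integral.

If $Q$ is not good, it has a visible cube of volume at least $c|Q|$. If $Q$ is good and $x \in P \cap \Omega_{k+1}$, choose $S$ with $\Lambda\ell(S) - \dist(x,S) > \rho_{k+1}(x)/2$. Then $S$ is visible and $x \in 3\Lambda S$. So the visible cubes have total volume at least $c|P \cap \Omega_{k+1}|$. This proves (\ref{eq:dichotomy}).

Fix $Q_0 \in \cW(\rho_k)$, and consider the pairs $(i,Q)$ with $i \ge k$, $Q \in \cW(\rho_i)$ and $Q \subset Q_0$. The sets $Q \setminus \Omega_{i+1}$ are essentially disjoint, so $\sum |Q| \le C|Q_0|$ over the pairs satisfying the first alternative. Over the others, orthogonality of martingale differences gives
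$$\sum m_Q^2|Q| \le C \int_{Q_0} |Df|^2 \le C m_{Q_0}^2 |Q_0|.$$
Let $Z$ be the union of the dyadic subcubes of $Q_0$ with $m_Q < \theta m_{Q_0}$. Summing over the maximal ones gives $|f(Z)| \le C\theta^n|f(Q_0)|$, and so $|Z| \le C\theta^{n\beta}|Q_0|$ by (\ref{eq:gehring}). A point of $Q_0 \cap \Omega_{k+M}$ belongs to the cubes of at least $M$ pairs. Therefore, for $0 < \theta < 1$,
$$|Q_0 \cap \Omega_{k+M}| \le C\left(\theta^{n\beta} + \frac{1}{\theta^2 M}\right)|Q_0|.$$
Take $\theta = M^{-1/4}$. The ball $B(x,\rho_k(x)/2)$ is covered by boundedly many cubes $Q_0$ of comparable size, so the sequence is thin.
\end{proof}

\section{The Factorization}

The path $F_\tau$ takes infinite time to reach $f$. As in the Cantor construction, we will run infinitely many parts of it at once, each inside the set reserved for it by the earlier ones. The parts are blocks of $M$ consecutive generations. The distortion caused by a partly completed block is bounded independently of $M$, whereas the room for corrections inside the next block grows with $M$.

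\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $f$ fixes $0$ and $e_1$ and that $\eps < 1$. It is enough to obtain factors of dilatation at most $e^{n(6n+1)\eps}$. Take $\rho_k$ and $F_\tau$ from Theorem \ref{thm:generations}.

\textbf{Step 1: the blocks.} Let $M$ be an integer, to be chosen. For $m \ge 0$ and $t \in [0,1]$, write $k = mM$ and $l = k + M$, and put
$$h = h_m^t = F_k^{-1} \circ F_{k+tM}.$$
This map is $C$-quasiconformal, and $|h - \id| \le \rho_k/4$ by (a). In particular, it preserves $\Omega_k$ and is the identity elsewhere.

If a quasiconformal map $g$ satisfies $\rho|D^2g| \le C|Dg|$ on $\Omega$, then Taylor's formula and quasisymmetry give $\rho(x)|Dg(x)| \approx \diam g(B(x,\rho(x)))$. By (a) and (b), this implies that $\rho_l|Dh| \le C\rho_k$ on $\Omega_l$. Differentiating $F_k \circ h = F_{k+tM}$ twice then yields
\begin{equation}\label{eq:block}
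\rho_l |D^2h| \le C|Dh| \qquad \text{on } \Omega_l.
\end{equation}
None of these constants depends on $M$. From (c), together with (b) for $F_k$, we also have
\begin{equation}\label{eq:speed}
\frac{|h_m^t - h_m^{t'}|}{\rho_k} + \frac{|Dh_m^t - Dh_m^{t'}|}{|Dh_m^t|} \le CM|t - t'| \qquad \text{a.e.\ on } \Omega_k
\end{equation}
whenever $|t - t'| \le 1/M$.

Let $(r_i)$ be the thin sequence that Lemma \ref{lemma:push} associates to $h$ and $(\rho_i)$. Then $\{r_i > 0\} = h(\Omega_i)$, $r_k \approx \rho_k$, and $r_l \circ h \approx \rho_l|Dh|$ on $\Omega_l$. With (\ref{eq:block}), this gives the following rule.
\begin{itemize}
\item[$(*)$] If $G$ is $A$-Lipschitz at scale $r_l$ and has values in a given compact set, then $h^*G$ is Lipschitz at scale $\rho_l$, with a constant depending only on $n$, $K$, $A$ and that set.
\end{itemize}

\textbf{Step 2: the targets.} On $\Omega_{mM}$ define
$$T_m^t = [F_0^*I, F_{mM}^*I]_t, \qquad U_m^t = (h_{m-1}^t)^* T_{m-1}^t, \qquad S_m^{t,s} = [U_m^t, T_m^t]_s,$$
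with $U_0^t = F_0^*I$. Thus $U_m^t$ is the structure that the previous block should leave behind, and $s \mapsto S_m^{t,s}$ leads from it back to the target $T_m^t$.

All these fields have values in a ball $\cK \subset \cS$ depending only on $n$ and $K$. By (b) and $(*)$, they are $A$-Lipschitz at scale $\rho_{mM}$, with $A = A(n,K)$. We enlarge $A$ so that it also bounds the constant given by $(*)$ for $1$-Lipschitz fields with values within distance $1$ of $\cK$. Note that $S_m^{0,s} = F_0^*I$ and $S_m^{1,s} = F_{mM}^*I$ for every $s$.

Now we choose the parameters. Take an integer $p \ge \diam \cK/\eps$. Let $M_1$ be given by Theorem \ref{thm:correct} for $\cK$, $\eps$, the modulus of the sequences $(r_i)$, and the Lipschitz constant $CA \ge 1$, where $C$ accounts for $r_k \approx \rho_k$. Put $M = pM_1$.

By (\ref{eq:speed}), the fields $U_m^t$ are Lipschitz in $t$, uniformly in $m$. Hence so are $S_m^{t,s}$ and $(h_m^t)^*S_m^{t,s}$, uniformly in $m$ and $s$. Choose $N = N(n,K,\eps)$ so large that changing $t$ by $1/N$ changes each of them by at most $\eps$ almost everywhere. From now on $t \in \{0, 1/N, \dots, 1\}$.

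\textbf{Induction step.} We construct quasiconformal maps $H_m^t$ with $H_m^0 = F_0$ and $H_m^1 = F_{mM}$, such that the fields $G_m^t = (H_m^t)^*I$ satisfy:
\begin{itemize}
\item[(1)] $G_m^t$ is $A$-Lipschitz at scale $\rho_{mM}$, and is within $\eps$ of $U_m^t$ on $\Omega_{mM}$;
\item[(2)] $d(G_m^t, G_m^{t+1/N}) \le (6n+1)\eps$ almost everywhere off $\Omega_{mM}$.
\end{itemize}
Start with $H_0^t = F_0$, and suppose that the $H_m^t$ are given.

For $t \ne 0, 1$, apply Theorem \ref{thm:correct} $p$ times in succession, beginning with $G_m^t$. The $i$th application starts at the scale $r_{k+(i-1)M_1}$ and has the target $S_m^{t,i/p}$. Consecutive targets are within $\eps$ of each other, so conclusion (ii) of one application supplies the hypotheses of the next. Call the resulting maps $\psi_1, \dots, \psi_p$. For $t = 0, 1$ the structure already equals all the targets, and we take $\psi_i = \id$. In every case put
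$$H_{m+1}^t = H_m^t \circ \psi_1 \circ \dots \circ \psi_p \circ h_m^t.$$
This has the required values at $t = 0$ and $t = 1$. Conclusion (ii) of the last application and the rule $(*)$ give (1) for $m+1$.

To check (2), note first that nothing changes off $\Omega_k$. Next consider the set $\Omega_{k+(i-1)M_1} \setminus \Omega_{k+iM_1}$, which does not depend on $t$. On its image under $h_m^t$, the maps $\psi_{i+1}, \dots, \psi_p$ are the identity, and so have derivative $I$ almost everywhere. By conclusion (i) of the $i$th application,
$$d\big(G_{m+1}^t, (h_m^t)^* S_m^{t,i/p}\big) \le 3n\eps$$
almost everywhere on this set. Our choice of $N$ now gives (2) for $m+1$.

\textbf{Passing to the limit.} By (1) and the choice of $N$, the inequality in (2) holds on $\Omega_{mM}$ as well. According to (\ref{eq:close}), the maps $g_j = H_m^{j/N} \circ (H_m^{(j-1)/N})^{-1}$ are $e^{n(6n+1)\eps}$-quasiconformal, and
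$$F_{mM} = g_N \circ \dots \circ g_1 \circ F_0.$$
The number $N$ depends on neither $m$ nor $R$. Let both tend to infinity with $2^{-mM}R \to 0$, so that $F_{mM} \to f$ locally uniformly. By inserting similarities, we may assume that $F_0$ and all the $g_j$ fix $0$ and $e_1$. This postcomposes the left side with similarities that subconverge to a rotation.

Along a subsequence all the factors converge. Since $R|D^2F_0| \le C|DF_0|$, the limit of $F_0$ is a linear $K_1$-quasiconformal map. By polar decomposition and taking a root of the positive part, it is a product of boundedly many maps of dilatation at most $e^{\eps}$. Absorbing the rotation into the last factor, we obtain the desired factorization of $f$.
\end{proof}

The hypothesis $n \ge 5$ was used only through (T2) and (T3); the rest of the argument needs only $n \ge 3$. The smoothing theory in (T2) is not available in dimension four, and we do not settle the conjecture there.

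\end{document}
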